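\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,cite}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf Symmetry breaking for interacting\\[2mm] quantum rotors on graphs}
\vskip 12mm
{\bf ABSTRACT}
\end{center}
\noindent
The ground state fluctuations of a free scalar field on a graph with Laplacian $L$ are
measured by $W_I^2=(L^{-1/2})_{II}$, and finiteness of this quantity has been put forward as
the criterion for spontaneous symmetry breaking. A free field has neither interactions nor
phase slips, and it is not evident that the criterion survives them. We prove that it does for
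the $U(1)$ quantum rotor model on every connected graph of bounded degree. At large stiffness
$\kappa$, the order parameter at vertex $I$ equals $\exp[-(1+o(1))W_I^2/4\kappa]$, uniformly
in the graph, its size and the vertex. Above a stiffness that depends only on the maximal
degree, the symmetry is therefore broken if and only if $W_I$ is finite. No homogeneity or
scaling is assumed. Two-point functions are determined in the same way by the fractional
resistance distance. Ground state order follows on the Sierpi\'nski gasket, on critical random
trees, and on some graphs of spectral dimension exactly one. The proof removes spacetime
vortices one at a time by means of a correlation inequality.

\tableofcontents

\section{Introduction}

Continuous symmetries resist being broken in low dimensions. This is the content of the
theorems of Mermin and Wagner \cite{MW} for thermal states and of Coleman \cite{Coleman} for
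relativistic vacua. The usual explanation is to assume order, compute the fluctuations of the
Goldstone field in the harmonic approximation, and observe that they diverge.

Evnin \cite{Evnin} has recently carried out this computation for quantum fields on general
graphs. For the standard free field, the width of the ground state at vertex $I$ is given by
$W_I^2=(L^{-1/2})_{II}$. This is related to a fractional version of resistance distance, and
for power-law spectra it diverges when the spectral dimension $d_s$ is at most one. The same
threshold appears in the spin-wave analysis of bosons on percolation clusters \cite{BMSV}, and
in the $n\to\infty$ limit of $O(n)$ rotors on graphs \cite{TT}. These computations are
Gaussian. A real Goldstone field is an angle, and its Euclidean histories contain vortices,
known in this context as quantum phase slips. Vortices can destroy order that the harmonic
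approximation would permit.

Proofs of order that account for this have needed strong geometric input. For quantum rotors on
$\Z^d$ with $d\ge2$, one has reflection positivity \cite{WPS}. For classical rotors, the method
of Garban and Spencer \cite{GS} uses special families of random paths, and it has been extended
to supercritical percolation clusters \cite{DG,DEG} and random geometric graphs \cite{DM}, all
Euclidean at large scales. In the plane, vortices are controlled by the expansion of Fr\"ohlich
and Spencer \cite{FS}; see \cite{AHPS} for a different approach. On general graphs, the
Mermin-Wagner theorem is well established \cite{Cassi}, and an averaged converse is discussed
in \cite{BCV}, but the vertex-by-vertex converse is false. Indeed, there are transient trees
with percolation threshold $1$. Their harmonic thermal fluctuations are finite at each vertex,
yet they do not order at any positive temperature.

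We shall show that at zero temperature there are no such exceptions. For strongly coupled
quantum rotors, the free-field criterion is necessary and sufficient on every connected graph
of bounded degree, and the free-field formula gives the logarithm of the order parameter with
arbitrarily small relative error. The reason is geometric. Every connected graph can be
threaded by a line, and together with imaginary time this line sweeps out a two-dimensional
sheet. The sheet is already enough to bind vortices.

Several ingredients of the proof are borrowed. The duplicated variables are Ginibre's
\cite{Ginibre}, and were applied to lattice Gaussian sums in \cite{RSD,AHPS}. Comparing two
different weights in this way is the idea of Wells' inequality \cite{BLP}, used to handle
dilution in \cite{DG}. Convex decompositions into neutral clusters, with superexponentially
growing scales, come from \cite{FS}, and the recursion for isolated clusters is a standard
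sparsity argument \cite{DRS}. What we add is an inequality that removes a single vortex while
keeping the weights Gaussian, and a way to iterate it on an arbitrary graph.

We first state the result and convert the rotor model into a network of integer currents. We
then remove the vortices from a square lattice, and finally turn to general graphs and to
examples.

\section{Rotors}

\subsection{A compact Goldstone field}

Let $G$ be a connected graph with degrees at most $\Delta$, and let $\Lambda$ be a finite
proper subset of its vertices, with $|\Lambda|=V$. Each $I\in\Lambda$ carries an angle $\phi_I$
and an integer charge $\pi_I=-i\del/\del\phi_I$. The remaining vertices are {\it grounded},
$\phi_I=0$, which selects a direction for the order. The Hamiltonian is
\beq\label{H}
H=\frac12\sum_{I\in\Lambda}\pi_I^2+\kappa^2\sum_{\langle IJ\rangle}\big[1-\cos(\phi_I-\phi_J)\big].
\eeq
It describes a network of Josephson junctions. It is also the Mexican hat model that motivates
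\cite{Evnin}, placed on $G$ with the modulus frozen at $h_0=\sqrt\kappa$. The ground state is
unique and positive, and we denote its expectation values by $\langle\cdot\rangle$.

Let $L$ be the graph Laplacian with its rows and columns restricted to $\Lambda$, and put
\beq
W_\sigma^2=\sigma^TL^{-1/2}\sigma,\qquad |\sigma|^2=\sum_I\sigma_I^2,\qquad\sigma\in\Z^\Lambda .
\eeq
If the cosine is expanded to second order and periodicity is ignored, one finds
$\langle\cos\sigma\cdot\phi\rangle=e^{-W_\sigma^2/4\kappa}$. For the full Hamiltonian we prove
the following.

\medskip\noindent{\bf Theorem.} {\it For every $\Delta$ and $\eps>0$ there is
$\kappa_0(\Delta,\eps)$ such that, for all $\kappa\ge\kappa_0$ and all $G$, $\Lambda$ and
$\sigma$ as above,}
\beq\label{main}
\exp\Big[-(1+\eps)\frac{W_\sigma^2}{4\kappa}\Big]\ \le\ \langle\cos\sigma\cdot\phi\rangle\ \le\
\exp\Big[-\Big(1-\frac{|\sigma|^2}{\kappa^2}\Big)\frac{W_\sigma^2}{4\kappa}\Big].
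\eeq

The new part is the lower bound. The upper bound follows from the standard complex translation
of McBryan and Spencer \cite{MS}, as follows. Write $\langle e^{i\sigma\cdot\phi}\rangle$ as a
Trotter integral over angles, with periodized Gaussian kernels between consecutive times, and
shift $\phi_I(t)\to\phi_I(t)+ia_I(t)$. Bounding each factor by its modulus gives
\beq\label{shift}
\ln\langle\cos\sigma\cdot\phi\rangle\le-\sigma\cdot a(0)+\int dt\,
\Big[\frac12|\dot a|^2+\kappa^2\sum_{\langle IJ\rangle}\big(\cosh(a_I-a_J)-1\big)\Big]
\eeq
for real $a$ of compact support, and by approximation for
$a(t)=(2\kappa\sqrt L)^{-1}e^{-\kappa\sqrt L|t|}\sigma$. For this choice,
\[
\int|\dot a|^2dt=\kappa^2\!\int a^TLa\,dt=\frac{\sigma\cdot a(0)}2=\frac{W_\sigma^2}{4\kappa},
\qquad (a_I-a_J)^2\le a^TLa\le\frac{|\sigma|^2}{4\kappa^2}.
\]
Since $\cosh z-1\le z^2(1+z^2)/2$ for $|z|\le1$, the upper bound in (\ref{main}) follows when
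$|\sigma|\le\kappa$, and it is trivial otherwise. Multiplying $a$ by
$b=\min(1/2,\kappa/|\sigma|)$ gives in addition
\beq\label{allk}
\langle\cos\sigma\cdot\phi\rangle\le e^{-bW_\sigma^2/4\kappa}\qquad\mbox{for every }\kappa>0 .
\eeq
From now on $\sigma$ is fixed, and $c,C$ denote positive absolute constants.

\subsection{A comparison inequality}

We shall deal with ratios of the form
\beq
f_F=\int_{\del n=\sigma}F\,d\mu\ \Big/\int_{\del n=0}F\,d\mu ,
\eeq
where $n$ is a configuration of currents, $\del$ is a linear map giving their sources, and $F$
is even and nonnegative. Call the measure $\mu$ {\it factorizing} if the substitution $n=x+y$,
$n'=x-y$ turns $\mu(dn)\mu(dn')$ into a positive superposition of products $\nu(dx)\nu(dy)$,
with each $\nu$ even. There are two basic examples.
\begin{itemize}
\item Haar measure on a closed subgroup $\Gamma$ of a Euclidean space. The $\nu$'s are the
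uniform measures on the cosets of $\Gamma$ in $\frac12\Gamma$.
\item The law of a symmetric $\pm1$ Poisson jump process. Given the jump times of both copies
together, $x$ and $y$ jump by $\pm\frac12$ with independent signs.
\end{itemize}
The property is preserved by products and by linear images. It is also preserved by
multiplication with $e^{-Q(n)/2}$ for a quadratic form $Q\ge0$, because
$Q(x+y)+Q(x-y)=2Q(x)+2Q(y)$.

{\it If $\mu$ is factorizing and the kernel $F(x+y)F'(x-y)$ is positive semidefinite, then}
\beq\label{gin}
f_F\ge f_{F'}.
\eeq
To see this, clear the denominators and fix $\nu$. Let $(\cdot,\cdot)$ be the semidefinite
scalar product defined by the kernel and $\nu$, and let $\chi_\pm$ be the indicator of
$\del x=\pm\sigma/2$. The two sides become $(\chi_+,\chi_+)$ and $(\chi_+,\chi_-)$. Evenness
gives $(\chi_-,\chi_-)=(\chi_+,\chi_+)$, so (\ref{gin}) is the Cauchy-Schwarz inequality.

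Taking $F=1$ gives what we shall call {\it monotonicity}: the ratio can only decrease when the
weight is multiplied by a nonnegative function of positive type. This covers adding a
nonnegative quadratic form to the action, and imposing a homogeneous linear constraint on
integer currents.

\subsection{Currents and discretization of time}\label{sectime}

In the charge basis, $\kappa^2[\cos(\phi_I-\phi_J)-1]$ generates jumps of a unit charge across
the edge $\langle IJ\rangle$, in either direction, at total rate $\kappa^2$. Matrix elements of
$e^{-N\tau H}$ are averages over these jumps with the weight
$\exp(-\frac12\int\sum_I\pi_I^2dt)$, and $e^{i\sigma\cdot\phi}$ injects the charges $\sigma$.

Fix small $\eta,\vartheta>0$ and divide time into $N$ intervals of length
$\tau=\vartheta/\kappa$, with $N$ even and the injection at time $N\tau/2$. We sum freely over
the initial charges, and with the weight $\exp[-\frac12(1+\eta)\tau\sum_I\pi_I^2]$ over the
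final ones. Both boundary states have positive overlap with the ground state. The ratio $f$ of
the total weights with and without the injection therefore tends to
$\langle\cos\sigma\cdot\phi\rangle$ as $N\to\infty$. If the injected charges are regarded as
additional integer variables, the measure is factorizing.

Split the jump process on each edge into three independent {\it strands}: a main strand of rate
$(1-2\eta)\kappa^2$ and two auxiliary strands of rate $\eta\kappa^2$. Within one interval, let
$q_\alpha(t)$ be the net charge carried by strand $\alpha$ since the start of the interval. Then
\beq
\sum_I\pi_I(t)^2\le(1+\eta)\sum_I\pi_I(0)^2+A\sum_\alpha q_\alpha(t)^2,\qquad A=6\Delta(1+1/\eta).
\eeq
By monotonicity, we may use the right-hand side in the action. We obtain a model of integer
currents on the sites $(I,t)$, $t=1,\dots,N$, with sources $\sigma$ at $t=N/2$ and with the
times $0$ and $N+1$ grounded. Currents are not required to be conserved at grounded sites. A
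current $q$ on a timelike edge has weight $e^{-rq^2/2}$, where $r=(1+\eta)\tau$ will be called
its {\it resistance}. On a strand it has weight
\beq
w(q)=\E\Big[1_{q(\tau)=q}\,\exp\Big(-\frac A2\int_0^\tau q(t)^2dt\Big)\Big].
\eeq
Let $\beta$ be the mean number of jumps of the strand per interval, and put
$\lambda^2=A\tau\beta\le A\vartheta^2$. We take $\vartheta$ so small that
$2A\vartheta^2\le\eta$. As $\kappa\to\infty$, $\beta$ diverges and $\lambda$ stays fixed.

\subsection{Gaussian weights}\label{secgauss}

Next we replace $w$ by a Gaussian. We call an edge {\it cut} if its current is forced to vanish.

{\it Given $\delta>0$, for all sufficiently large $\kappa$, the ratio $f$ is at least its
average over the following random model. Each strand in each interval is independently cut with
probability $\delta$, and otherwise has resistance $v/\beta$, where $v=1+2\lambda^2\le1+\eta$.}

We start from the shape of $w$. With $z=q/\sqrt\beta$ and $\beta\to\infty$,
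\beq\label{clt}
\sqrt\beta\,w(q)\to\psi(z)=\Big(\frac{\lambda}{2\pi\sinh\lambda}\Big)^{1/2}e^{-z^2\lambda\coth\lambda/2},
\eeq
uniformly for bounded $z$. Indeed, the probability $P(q)=e^{-\beta}I_q(\beta)$ of $q(\tau)=q$
obeys the local central limit theorem. Given this event, the numbers of upward and downward
jumps are $(1+o(1))\beta/2$ in probability, and their times are independent and uniform. By
Donsker's theorem for empirical processes, the rescaled path converges to a Brownian bridge
from $0$ to $z$. The resulting expectation is the harmonic oscillator kernel (\ref{clt}).

We also need bounds valid for all $q$ and all $\beta\ge1$:
\beq\label{tails}
c\,e^{-(1+\lambda^2)z^2/2-|z|}\le\sqrt\beta\,w(q)\le Ce^{-|z|}.
\eeq
The upper bound follows from $w\le P$, by shifting the Fourier integral for $P$ by
$\pm i/\sqrt\beta$. For the lower bound, take $q\ge0$ and let $m$ be the number of jumps.
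Bessel's equation says that $\E[m^2|q]=\beta^2+q^2$, and the recurrence for $I_q$ gives
\[
\frac{P(q-1)}{P(q)}=\frac{q+\E[m|q]}\beta\le\frac{q+\sqrt{\beta^2+q^2}}\beta\le e^{q/\beta}.
\]
Hence $P(q)\ge c\beta^{-1/2}e^{-q(q+1)/2\beta}$. Given $m$ and $q$, the mean of $q(t)^2$ is at
most $q^2+m$. Jensen's inequality then yields
$w(q)\ge P(q)\exp[-\lambda^2(q^2+\beta+q)/2\beta]$, which proves (\ref{tails}).

Since $v>\lambda\coth\lambda$, we can write $\psi(z)=\int e^{-v(z-u)^2/2}\gamma(du)$ with a
finite Gaussian measure $\gamma$. Define
\[
w_1(q)=\frac{1-1/M}{\sqrt\beta}\int_{|u|\le M}e^{-v(z-u)^2/2}\gamma(du),\qquad w_2=w-w_1 .
\]
For fixed $M$ and large $\beta$ we have $w_2\ge0$. For large $|z|$ this follows from
(\ref{tails}) and $v>1+\lambda^2$, and for the remaining $z$ from (\ref{clt}). Taking first $M$
and then $\beta$ large makes $\sup_q\sqrt\beta\,w_2$ arbitrarily small. Together with
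(\ref{tails}), this gives
\beq\label{w2}
\sqrt\beta\,w_2(q)\le\delta_1e^{-|z|/2},\qquad\sqrt\beta\,w(q)\ge c\,e^{-2z^2},
\eeq
with $\delta_1$ as small as we wish.

We now treat the strands one at a time, so that every other edge has weight $w$, is Gaussian,
or is cut. All these weights are factorizing and have positive Fourier series. For $w$, the
latter follows by linearizing its action with a Brownian motion $B$:
\[
\sum_qw(q)e^{iq\phi}=\E\exp\Big(\frac\beta\tau\int_0^\tau\big[\cos(\phi+\sqrt AB_t)-1\big]dt\Big).
\]
Let $Z(q)$ be the total weight of the other edges when there are no sources and the chosen
strand carries the current $q$. It is the Fourier transform of a positive measure.
Consequently, $\sum_qe^{-2(q-j)^2/\beta}Z(q)$ is maximized over integers $j$ at $j=0$. Using
$e^{-|z|/2}\le C\sum_{l\in\Z}e^{-|l|/2}e^{-2(q-\lfloor l\sqrt\beta\rfloor)^2/\beta}$ and
(\ref{w2}), we get
\[
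\delta'\equiv\frac{\sum_qw_2(q)Z(q)}{\sum_qw(q)Z(q)}\le C\delta_1\le\delta,
\qquad f=(1-\delta')f_{w_1}+\delta'f_{w_2}.
\]
The kernel $w_1(x+y)e^{-v(x-y)^2/2\beta}$ is a positive superposition of kernels of the form
$\chi(x)\chi(y)$, and the kernel $w_2(x+y)1_{x=y}$ is diagonal and nonnegative. By (\ref{gin}),
$f_{w_1}\ge f_{\rm Gauss}$ and $f_{w_2}\ge f_{\rm cut}$. Finally $f_{\rm Gauss}\ge f_{\rm cut}$
by monotonicity, so $\delta'$ can be raised to $\delta$. This proves the claim, with a
threshold for $\kappa$ that depends only on $\Delta,\eta,\vartheta,\delta$.

\section{Lattices}

\subsection{Removing one vortex}

We are left with integer currents $n_e$ on the edges of a finite network, with the action
$Q(n)/2$, where $Q(n)=\sum_er_en_e^2$. If the currents were real, $f$ would be given by the
least dissipated power. Integrality is what produces vortices, and we shall relax it gradually.

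A current with $\del n=0$ will be called a cycle. For a space $U$ spanned by integer cycles,
let $\Gamma_U$ be the closed group of sums of an integer current and an element of $U$. Let
$f(U,Q)$ be the ratio defined by the weight $e^{-Q/2}$ and Haar measure on $\Gamma_U$. We say
that the cycles in $U$ have been {\it released}. Initially $U=0$, and once all cycles are
released,
\beq\label{thomson}
f(U,Q)=\exp\Big[-\frac12\min_{\del n=\sigma}Q(n)\Big],
\eeq
with the minimum over real currents. The following inequality is the main tool.

{\it Let $0<\omega\le1/e$, and let $g\in\Gamma_U$ be a cycle with $Q(g)\le1/\ln(1/\omega)$. Let
$Q'$ be obtained from $Q$ by doubling the resistances on the support of $g$. Then}
\beq\label{trial}
f(U,Q)\ \ge\ (1-\omega)\,f(U+\R g,\,Q)+\omega\,f(U,Q').
\eeq

If $g\in U$, this is monotonicity. Otherwise, dividing $g$ by an integer if necessary, we may
assume $\Gamma_U\cap\R g=\Z g$. Put $E=Q(g)\le1$. The group $\Gamma_{U+\R g}$ splits as
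$\Gamma'\oplus\R g$, with $\Gamma'$ closed and $Q$-orthogonal to $g$. Moreover,
\[
\Gamma_U=\{n+tg:\ n\in\Gamma',\ t\in u(n)+\Z\},
\]
where $u$ is a continuous homomorphism $\Gamma'\to\R/\Z$, which we lift to a linear function.
By Poisson summation, the sum over $t$ multiplies the Gaussian weight on $\Gamma'$ by a
constant times
\[
\theta_E(u)=\sum_{q\in\Z}\xi^{2q^2}e^{2\pi iqu},\qquad\xi=e^{-\pi^2/E}.
\]
Releasing $g$ replaces this factor by $1$. Changing $Q$ to $Q''(n)=Q(n)+Q(n,g)^2/E$ replaces it
by $\theta_{2E}$.

Put $\alpha=\sum_{q\ne0}\xi^{q^2}$, and compare $F=\theta_E$ with
$F'=1-\alpha+\alpha\theta_{2E}$. The Fourier coefficients $\nu_p$ of $F'$ satisfy
$\alpha\xi^{p^2}\le\nu_p\le\xi^{p^2}$. The kernel in (\ref{gin}) is
\[
F(x+y)F'(x-y)=\sum_{j,l}M_{jl}\,e^{2\pi iju(x)}e^{-2\pi ilu(y)},\qquad M_{p+q,\,p-q}=\xi^{2q^2}\nu_p,
\]
with the other entries zero. The matrix $M$ is symmetric, $M_{jj}=\nu_j$, and
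\[
\frac{M_{p+q,\,p-q}}{\sqrt{\nu_{p+q}\nu_{p-q}}}\le\frac{\xi^{2q^2+p^2}}{\alpha\,\xi^{p^2+q^2}}=\frac{\xi^{q^2}}\alpha .
\]
When the diagonal is normalized to $1$, the off-diagonal entries in each row thus sum to at
most $1$. Hence $M$ is positive semidefinite, and (\ref{gin}) gives
\[
f(U,Q)\ge f_{F'}=(1-\omega')f(U+\R g,Q)+\omega'f(U,Q'').
\]
Here $\omega'$ is the share of $\alpha\theta_{2E}$ in the denominator of $f_{F'}$. As
$\theta_{2E}\le1+\alpha$, we have $\omega'\le2\alpha\le e^{-1/E}\le\omega$. Since $\theta_{2E}$
is of positive type, $f(U+\R g,Q)\ge f(U,Q'')$, and so $\omega'$ can be raised to $\omega$.
Lastly, $Q''\le Q'$ by the Cauchy-Schwarz inequality, and (\ref{trial}) follows.

We read (\ref{trial}) as a {\it trial} decided by a fresh coin. With probability $1-\omega$ the
trial succeeds, and $g$ is released at no cost. With probability $\omega$ it fails, and the
resistances along $g$ are doubled. If each trial is chosen using only the past, $f$ is a
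nonnegative supermartingale. Its initial value is then at least its expectation at any almost
surely finite stopping time.

We also need a deterministic way to release cycles. {\it Let $c_1,\dots,c_m$ be integer cycles,
and let $d_1,\dots,d_m$ be linear functions with integer coefficients that vanish on $U$ and
satisfy $d_j(c_l)=\delta_{jl}$. Put $\Pi n=n-\sum_jd_j(n)c_j$ and
$U'=U+{\rm span}\{c_j\}$. For positive definite $Q'$,}
\beq\label{pin}
f(U,Q)\ge f(U',Q')\qquad\mbox{\it if}\quad Q'(n)\ge Q(\Pi n)\ \mbox{\it for all }n.
\eeq
Indeed, imposing $d_j=0$ for all $j$ lowers $f$ and leaves a subgroup $\Gamma_0$ of $\Gamma_U$.
Each element of $\Gamma_{U'}$ is uniquely $n+\sum_jt_jc_j$ with $n\in\Gamma_0$ and $t_j$ real.
Integrating out the $t_j$ gives the form $\min_tQ'(n+\sum_jt_jc_j)\ge Q(n)$ on $\Gamma_0$, so
monotonicity applies. If $U'$ contains all cycles, the cycles in $\Gamma_0$ form the vector
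space $U$, and the first step already gives
\beq\label{pinlast}
f(U,Q)\ge e^{-Q(\Pi n)/2}\qquad\mbox{for every real }n\mbox{ with }\del n=\sigma .
\eeq

\subsection{Vortices on the square lattice}\label{secsheet}

By the {\it sheet} we mean the square lattice with sites $(i,t)$, $1\le i\le V$, $1\le t\le N$,
joined to grounded sites at $i=0,V+1$ and $t=0,N+1$. Any further edges may be attached to its
sites; they play no role in this section. The sheet edges have resistances $r_e\le\rho$. Each
spacelike edge is cut independently with probability at most $\delta$. To remain within the
setting of (\ref{trial}), we give cut edges a large resistance $R$ in place of $r_e$. No
estimate will depend on $R$, so $R\to\infty$ can be taken at the end.

The plaquettes $p$ form a rectangular grid, in which we use the $\ell^1$ distance. Let $c_p$ be
the unit circulation around $p$. The cycle $\sum_ph(p)c_p$ carries the current
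$\pm[h(p)-h(p')]$ on the edge between $p$ and $p'$. Introduce the scales
\beq
s_{k+1}=s_k^{3/2},\qquad k=0,1,\dots
\eeq
Throughout, $s_0$ is taken sufficiently large, and then $\rho$ and $\delta$ sufficiently small.
These choices do not depend on $V$ or $N$.

In a preliminary round, numbered $-1$, we make a trial with $g=c_p$ and $\omega=s_0^{-300}$ for
each plaquette that has no cut edge. This is allowed because $Q(c_p)\le8\rho$ when the turn of
$p$ comes. Let $S_0$ be the set of plaquettes that have not been released.

In round $k\ge0$, a {\it cluster of order $k$} is a nonempty set $K\subset S_k$ of diameter at
most $s_k$ whose distance from $S_k\setminus K$ exceeds $s_{k+1}/10$. Its lexicographically
first element $o$ is its root. For each cluster we shall make one trial, with
$\omega=s_{k+1}^{-300}$, whose success releases $c_K=\sum_{p\in K}c_p$. The coin is labelled by
$o$ and $k$. Removing the successful clusters from $S_k$ defines $S_{k+1}$. In the language of
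vortices, such a cluster has been made neutral. The ball of radius $2s_k$ around its root is
called a {\it hole} of order $k$.

The cycle used in the trial must have small energy and must avoid the earlier holes. Let $D_k$
be the path distance on the grid of plaquettes when steps inside holes of order less than $k$
have length zero. These shortcuts have a limited effect:
\beq\label{short}
\tfrac12|p-p'|-s_k\le D_k(p,p')\le|p-p'| .
\eeq
To prove the lower bound, suppose that $D_j(p,p')\ge\gamma_j|p-p'|-s_j$ for all $p,p'$, which
holds with $\gamma_0=1$. In any path from $p$ to $p'$, successively discard the portion between
the first and last visits to a hole of order $j$. If $m$ portions are discarded, $m+1$ pieces
remain, and none has a step inside such a hole. Let $\Sigma$ be the sum of their end-to-end
distances. Holes of order $j$ have diameter at most $4s_j$ and are at least $s_{j+1}/20$ apart,
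so
\[
m\le1+20\Sigma/s_{j+1},\qquad|p-p'|\le\Sigma+4s_jm .
\]
The $D_{j+1}$-length of the path is then at least
\[
\gamma_j\Sigma-(m+1)s_j\ge(\gamma_j-100s_j/s_{j+1})|p-p'|-6s_j .
\]
We can take $\gamma_{j+1}=\gamma_j-100s_j^{-1/2}$, which stays above $1/2$. This proves
(\ref{short}).

Let $\chi_k(x)$ equal $1$ for $x\le2s_k$, vanish for $x\ge s_k^{5/4}$, and be linear in $\ln x$
in between. For a cluster $K$ with root $o$ we use
\beq\label{test}
g=\sum_p\chi_k\big(D_k(o,p)\big)\,c_p .
\eeq
The coefficients equal $1$ on $K$, vanish on $S_k\setminus K$, and are constant on each cluster
released in an earlier round. Thus $g\in c_K+U$, as required. If $\ell$ is the distance of an
edge $e$ from $o$, (\ref{short}) gives
\beq\label{grad}
|g_e|\le\frac C{\ell\ln s_k},\qquad g_e=0\quad\mbox{unless}\quad2s_k-1\le\ell\le4s_k^{5/4}.
\eeq
In particular, the cycles used in the same round have disjoint supports.

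Every edge that is cut, or was doubled in an earlier round, lies within $s_l/2$ of a point of
$S_l$ for some $l\le k$. If that point has since been released, the edge is inside a hole.
Otherwise the edge is within $s_k/2$ of $S_k$. In both cases $g_e=0$. It follows that
\[
Q(g)\le\frac{C\rho}{\ln s_k}\le\frac1{300\ln s_{k+1}},
\]
so the trial is allowed. It also follows that uncut resistances never exceed $4\rho$.

Let $P_k$ be the largest probability that a given plaquette lies in $S_k$. By induction, the
event $p\in S_k$ depends only on the coins and cuts within distance $s_k/5$ of $p$. Suppose that
$p\in S_{k+1}$. Either $p$ belongs to a cluster whose coin failed, or there is $p'\in S_k$ with
$s_k/2<|p-p'|\le s_{k+1}/5$. (Without such a $p'$, the points of $S_k$ within $s_k/2$ of $p$
form a cluster.) The events $p\in S_k$ and $p'\in S_k$ are independent, so
\beq\label{rec}
P_{k+1}\le s_{k+1}^{-300}+s_{k+1}^2P_k^2,\qquad P_0\le s_0^{-300}+2\delta .
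\eeq
Hence $P_k\le s_k^{-299}$ for all $k$, and $S_k$ almost surely becomes empty after finitely
many rounds.

\subsection{Neutral clusters}\label{secneutral}

At this point $S_0$ is partitioned into neutral clusters, and only the cycles internal to them
remain to be released. For each non-root plaquette $p$ of a cluster, go from the root $o$ to
$p$, first in the space direction and then in the time direction. Let $d_p(n)$ be the current
crossing this path, with the sign chosen so that $d_p(\sum_{p'}h(p')c_{p'})=h(p)-h(o)$. These
$d_p$ and $c_p$ satisfy the conditions of (\ref{pin}).

The two plaquettes bordering a cut edge belong to the same cluster and are neighbors in the
time direction. The current on that edge is therefore $\pm(d_p-d_{p'})$, with $d_o=0$, so
$\Pi n$ vanishes on it and $R$ drops out. Furthermore, $\Pi n$ differs from $n$ only on edges
bordering $S_0$. A cluster of order $k$ has at most $Cs_k^2$ such edges, and on each of them
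$(\Pi n)_e^2$ is at most $Cs_k$ times the sum of $n^2$ over its hole. All doubled edges lie in
holes, and holes of equal order are disjoint. We can thus apply (\ref{pin}) with the sheet
resistances
\beq\label{sheet}
r_e+\rho\sum_{k\ge0}s_k^4X_k(e),
\eeq
where $X_k(e)$ is the indicator that $e$ is within $2s_k$ of $S_k$.

In summary, {\it $f$ is at least its average in a network where all cycles of the sheet are
released, no sheet edge is cut, and the sheet resistances are given by (\ref{sheet})}. The
variable $X_k(e)$ depends only on coins and cuts within $3s_k$ of $e$, and
$\E X_k(e)\le Cs_k^{-297}$.

\section{Graphs}

\subsection{A sheet with chords}\label{secembed}

We return to the random network of section~\ref{secgauss} and locate a sheet in it, using a
classical ordering of the vertices of a tree \cite{Sekanina}. Merge the grounded vertices of
$G$ into one and choose a spanning tree rooted there. Walk around this tree, crossing each edge
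twice, and assign the two auxiliary strands of the edge to the two crossings. Number the
vertices of $\Lambda$ from $1$ to $V$ along the walk: those at even depth on the first visit,
and those at odd depth on the last. The start and end of the walk are numbered $0$ and $V+1$.

A step out of an odd vertex either enters a new even vertex or leaves the odd vertex for good.
Consecutive numbers are therefore at most three steps apart. At each time, we force the
currents along these steps to be equal, and we set the currents on unused auxiliary strands to
zero. This lowers $f$. It produces an edge from $(i,t)$ to $(i+1,t)$ whose resistance is the sum
over at most three strands, and which is cut if any of them is. With the timelike edges, we
obtain a sheet. Each main strand becomes a {\it chord}: a family of edges joining $(i,t)$ to
$(j,t)$ for all $t$, with $j=0$ if one end is grounded. At most $\Delta$ chords end in each of
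the columns $1,\dots,V$.

The theorem will follow from the next statement. {\it For every $\Delta$ and $\zeta>0$ there is
$\delta>0$ with the following property. Take a sheet with chords as above, with all resistances
$r_e\le\rho\le\delta$, and cut each spacelike or chord edge independently with probability at
most $\delta$. Then}
\beq\label{network}
\E f\ge\exp\Big[-\frac12\sum_e(r_e+\zeta\rho)\,n_e^2\Big]\qquad
\mbox{\it for every real }n\mbox{ \it with }\del n=\sigma .
\eeq

\subsection{Vortices on the chords}

To prove (\ref{network}), we first release the sheet, arriving at (\ref{sheet}). From here on,
$s_0$ may depend on $\Delta$ and $\zeta$. Each chord has plaquettes labelled by $t=0,\dots,N$,
bounded by consecutive chord edges and by timelike edges of the sheet. Together with the sheet
plaquettes they span all cycles, since they can be used to cancel any currents on the chords.

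We run the procedure of section~\ref{secsheet} on every chord, with the grid of plaquettes
replaced by the interval $\{0,\dots,N\}$. Each chord has its own sets $S_k$, clusters, holes
and distances $D_k$, and (\ref{short}) holds with the same proof.

The cycle for a cluster with root $o$ on the chord $(i,j)$ is built as follows. Consider the
path that runs along the sheet from column $0$ to column $i$, across the chord to $j$, and back
along the sheet to $0$. Label its steps by consecutive integers $m$, with $m=0$ for the chord.
Its product with time is a strip of plaquettes $c_{m,t}$, which we orient consistently. Put
\beq
g=\sum_{m,t}\chi_k\big(\max\{|m|,D_k(o,t)\}\big)\,c_{m,t}.
\eeq
All sheet plaquettes are already released, so $g\in c_K+U$. The bounds (\ref{grad}) hold on the
strip, with $\ell=|m|+|t-o|$. Where the two halves of the strip overlap in the sheet, their
currents add. As before, $g$ avoids the cut and previously doubled edges of the chord. Hence
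\beq\label{chorden}
Q(g)\le\frac C{\ln s_k}\Big(\rho+\sum_{\rm ends}\sum_ea_e\tilde r_e\Big).
\eeq
Here $\tilde r_e$ are the present resistances of the sheet, and the ends are the ungrounded
columns among $i$ and $j$. For the end $i$, we set $a_e=c/(\ell^2\ln s_k)$ if the sheet edge
$e$ is at a distance $\ell\in[s_k,4s_k^{5/4}]$ from $(i,o)$, and $a_e=0$ otherwise, and likewise
for $j$. The constant is chosen so that $\sum_ea_e\le1$ and $a_e\le s_k^{-2}$.

The new difficulty is that different chords share the sheet, and a failure on one chord can
spoil the trials on others. The following rules keep this interference under control.
\begin{itemize}
\item In round $k\ge-1$ we toss a coin with failure probability $s_{k+1}^{-300}$ for {\it every}
chord and time $o$, in a fixed order. The {\it zone} of the coin consists of the sheet edges
within $4s_k^{5/4}$ of its ends at time $o$. For $k=-1$, the zone is just the timelike edges of
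the plaquette.
\item A coin is {\it blocked} if its zone meets the zone of an earlier failed coin of the same
round. It is also blocked if, at the start of the round, $\sum_ea_e\tilde r_e>2\rho$ at one of
its ends. For $k=-1$, the latter condition is replaced by $\tilde r_e>\rho$ somewhere in the
zone.
\item A trial called for by the procedure is made only if its coin is not blocked. Otherwise
the plaquette or cluster passes into $S_{k+1}$.
\item Whenever a coin fails, with or without a trial, we double those resistances in its zone
that have not yet been doubled in this round. If there was a trial, we also double the chord
edges in the support of $g$.
\end{itemize}
By (\ref{chorden}), every trial that is made is allowed; in round $-1$ we have
$Q(c_p)\le6\rho$. On failure, all the doubling required by (\ref{trial}) takes place, and any
further doubling only lowers $f$. Thus $f$ is again a supermartingale. The purpose of the rules
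is that the sheet resistances now depend only on (\ref{sheet}) and the coins, and not on the
clusters of the chords.

Let $Y_j(e)=1$ if $X_j(e)=1$ or $e$ lies in the zone of a failed coin of round $j-1$, and let
$Y_j(e)=0$ otherwise. An edge is doubled at most once per round. Considering the largest $j$
with $Y_j(e)=1$, we find that at all stages
\beq\label{Y}
\tilde r_e\le r_e+\rho\sum_{j\ge0}s_j^5Y_j(e),\qquad\E Y_j(e)\le s_j^{-296}.
\eeq
An edge lies in at most $C\Delta s_j^2$ zones of round $j-1$, each containing at most $Cs_j^2$
edges. So $Y_j(e)$ shares underlying coins or cuts with at most $s_j^5$ of the variables
$Y_j(e')$.

We claim that a coin of round $k\ge0$ is blocked with probability at most $s_k^{-20}$. Blocking
by an earlier failure has probability at most $s_{k+1}^{-295}$. By (\ref{Y}), the other kind of
blocking requires
\[
T_j\equiv\sum_ea_eY_j(e)>s_j^{-6}
\]
for some $j$ and one of the ends. By Markov's inequality, the indices with $s_j^{11}>s_k$
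contribute a probability at most $\sum_js_j^{-290}\le2s_k^{-26}$. For the other indices, expand
$T_j^m$ one factor at a time. A new variable $Y_j(e)$ is independent of the previous ones,
except for at most $ms_j^5$ choices of $e$. Therefore
\[
\E\,(s_j^6T_j)^m\le\big(s_j^{-290}+m\,s_j^{11}s_k^{-2}\big)^m\le e^{-m},\qquad m=\lceil30\ln s_k\rceil .
\]
There are at most $k$ such indices, each contributing at most $s_k^{-30}$. This proves the
claim.

We can now repeat the recursion. On a given chord, the event $t\in S_k$ is determined, by
induction, by two sets of data. The first consists of the chord coins and cuts at times within
$s_k/5$ of $t$. The second consists of the resistances (\ref{sheet}) within $s_k/5$ of the ends
of the chord at time $t$. Dropping the terms of order $k$ and higher from (\ref{sheet}) changes
the event with probability at most $s_k^{-100}$. After this truncation, the event depends only
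on independent variables at times within $s_k/4$ of $t$. Truncated events at times more than
$s_k/2$ apart are thus independent.

Let $P'_k$ be the largest probability that a given chord plaquette lies in $S_k$. Allowing for
a blocked root within distance $s_k$, the argument for (\ref{rec}) gives
\beq
P'_{k+1}\le s_{k+1}^{-300}+3s_k^{-19}+s_{k+1}\big[(P'_k+s_k^{-100})^2+2s_k^{-100}\big].
\eeq
Since $P'_0\le2\delta+C\Delta s_0^{-296}$, we conclude that $P'_k\le s_k^{-10}$ for all $k$.
Almost surely, the sets $S_k$ of all chords become empty after finitely many rounds, and we
stop there.

It remains to release the interiors of the neutral clusters. As in section~\ref{secneutral},
let $d_p(n)$ be the total signed current on the chord edges between $p$ and its root. Then
$\Pi n$ vanishes on cut edges, and (\ref{pinlast}) applies. Let $\tilde Q$ be the final form
with the resistances of the cut edges reset to $r_e$, so that $Q(\Pi n)=\tilde Q(\Pi n)$.

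Fix a real $n$ with $\del n=\sigma$. In $\tilde Q$, a chord edge has resistance at most $4\rho$,
and has resistance $r_e$ unless it is within $s_k$ of $S_k$ for some $k$. With (\ref{Y}), this
gives
\[
\E\,\tilde Q(n)\le\sum_e(r_e+\rho/s_0)\,n_e^2 .
\]
Each edge borders at most $2\Delta$ chord plaquettes, so
$\tilde Q(n-\Pi n)\le2\Delta\sum_p\tilde Q(c_p)\,d_p(n)^2$. If $p$ belongs to a cluster of
order $k$, then $p\in S_k$, and $d_p(n)^2$ is at most $s_k$ times the sum of $n_e^2$ over the
edges of that chord within $s_k$ of $p$. By (\ref{Y}), $\E\,\tilde Q(c_p)^2\le C\rho^2$, and so
$\E[\tilde Q(c_p)1_{p\in S_k}]\le C\rho s_k^{-5}$. Hence
\[
\E\,\tilde Q(n-\Pi n)\le C\Delta\rho\sum_ks_k^{-3}\sum_en_e^2\le\frac\rho{s_0}\sum_en_e^2 .
\]
By the triangle inequality, $\E\,\tilde Q(\Pi n)\le\sum_e(r_e+C\rho s_0^{-1/2})n_e^2$. We take
$s_0$ so large that $Cs_0^{-1/2}\le\zeta$ and apply Jensen's inequality to (\ref{pinlast}).
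This proves (\ref{network}).

\subsection{The order parameter}

We now collect the constants for the network of section~\ref{secembed}. With
$\tau=\vartheta/\kappa$, the resistances of its timelike edges, chord edges and spacelike sheet
edges are at most
\[
(1+\eta)\tau,\qquad\frac{1+\eta}{(1-2\eta)\kappa^2\tau},\qquad\frac{3(1+\eta)}{\eta\kappa^2\tau},
\]
respectively. Let $\rho$ be the largest of these numbers. For fixed $\eta$ and $\vartheta$, all
three are constant multiples of $1/\kappa$.

Given $\eps$, choose $\eta$ with $(1+\eta)/(1-2\eta)\le1+\eps/2$, and then $\vartheta$ as in
section~\ref{sectime}. Next choose $\zeta$, independently of $\kappa$, so that $r_e+\zeta\rho$
is at most $(1+\eps)\tau$ on timelike edges and at most $(1+\eps)/\kappa^2\tau$ on chords. This
fixes $\delta$ in (\ref{network}). Finally, choose $\kappa_0$ so that, for $\kappa\ge\kappa_0$,
we have $\rho\le\delta$ and section~\ref{secgauss} applies with cutting probability $\delta/3$.
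All these choices depend only on $\Delta$ and $\eps$.

In (\ref{network}) we take $n$ to vanish on the spacelike sheet edges. What remains is the
product of the original graph with the time axis, with resistances $\tau$ and $1/\kappa^2\tau$
up to the factor $1+\eps$. Grounding at finite times only lowers the least dissipated power, so
this power is at most $1+\eps$ times
\beq
\int_{-\pi}^\pi\frac{dx}{2\pi}\,\sigma^T\Big[\frac{2-2\cos x}\tau+\kappa^2\tau L\Big]^{-1}\sigma
=\sigma^T\big[\kappa^2L\,(4+\kappa^2\tau^2L)\big]^{-1/2}\sigma\le\frac{W_\sigma^2}{2\kappa}.
\eeq
Sending $N\to\infty$ gives the lower bound in (\ref{main}) and completes the proof of the
theorem.

\subsection{Resistance distance, spectral dimension and fractals}

Take $\sigma$ to be a unit charge at $I$, or a pair of opposite unit charges at $I$ and $J$.
Then (\ref{main}) says that, as $\kappa\to\infty$,
\beq\label{onetwo}
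-\ln\langle\cos\phi_I\rangle=(1+o(1))\frac{W_I^2}{4\kappa},\qquad
-\ln\langle\cos(\phi_I-\phi_J)\rangle=(1+o(1))\frac{\Omega^{(1/2)}_{IJ}}{4\kappa},
\eeq
uniformly in $G$, $\Lambda$, $I$ and $J$ at fixed $\Delta$. Here
$\Omega^{(1/2)}_{IJ}=L^{-1/2}_{II}+L^{-1/2}_{JJ}-2L^{-1/2}_{IJ}$ is the fractional resistance
distance of \cite{Evnin}, formed with the grounded Laplacian. Averaging the first relation over
$I$ shows that ${\rm Tr}\,L^{-1/2}/V$, the averaged variance studied there, determines the
geometric mean of the order parameter of the interacting model.

Because the errors are uniform, we can let $\Lambda$ exhaust an infinite graph at fixed
$\kappa$. Grounded heat kernels increase with $\Lambda$, so $W_I^2$ increases to
\beq\label{heat}
W_I^2=\frac1{\sqrt\pi}\int_0^\infty\frac{dt}{\sqrt t}\,(e^{-tL})_{II}
=\frac2\pi\int_0^\infty dx\,(L+x^2)^{-1}_{II},
\eeq
where $L$ is now the Laplacian of $G$. Finiteness of this integral is equivalent to transience
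of $G\times\Z$, and does not depend on $I$. From (\ref{main}) and (\ref{allk}) we obtain a
complete dichotomy.

{\it If (\ref{heat}) diverges, then $\langle\cos\phi_I\rangle\to0$ at every vertex and for every
$\kappa$. If it converges, then $\liminf_\Lambda\langle\cos\phi_I\rangle\ge e^{-W_I^2/2\kappa}>0$
at every vertex and for every $\kappa\ge\kappa_0(\Delta,1)$.}

If the return probability decays as $t^{-d_s/2+o(1)}$, there is thus order at large stiffness
for $d_s>1$, and none for $d_s<1$. This $d_s$ is the local spectral dimension, which on
inhomogeneous graphs can differ from the one defined by the eigenvalue density. Multiplying
$x^2$ in (\ref{heat}) by the degree matrix changes the integral by a bounded factor, so known
estimates for simple random walks can be used.

The Sierpi\'nski gasket graph has $d_s=2\ln3/\ln5>1$ \cite{Jones}, and the ground state of
(\ref{H}) on it has true order at large $\kappa$. (For a recent study of a quantum XY model on
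this geometry, reporting quasi-long-range order, see \cite{gasket}.) The same holds almost
surely on the incipient infinite percolation cluster of a regular tree, where $d_s=4/3$
\cite{BK}, and on the uniform spanning tree of $\Z^2$, where $d_s=16/13$ \cite{BM}. In these two
trees, every vertex can be separated from infinity by removing a single edge, and in infinitely
many ways. The stiffness needed for order is nevertheless bounded by the same constant as on any
other graph of that maximal degree.

At $d_s=1$, the spectral dimension does not decide the matter, but (\ref{heat}) does. Consider
the wedges
\[
G_a=\{(x,y)\in\Z^2:\ |y|\le\ln^a(2+|x|)\},\qquad a>0 .
\]
Their volume growth is linear up to logarithms, and all have $d_s=1$. By Lyons' criterion for
wedges in $\Z^3$ \cite{Lyons}, $G_a\times\Z$ is transient exactly when
$\sum_{n\ge2}1/(n\ln^an)$ converges. Strongly coupled rotors on $G_a$ therefore break the
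symmetry if and only if $a>1$.

\section{Conclusions}

We have shown that the free-field criterion for symmetry breaking on graphs is exact for an
interacting model with a compact Goldstone field. Once the stiffness exceeds a constant set by
the maximal degree, phase slips and anharmonicity change the logarithm of the order parameter
only by a small relative amount, whatever the geometry. The diagonal of $L^{-1/2}$ and the
fractional resistance distance thereby acquire a direct meaning for Josephson networks.

The result has definite limits. It concerns $U(1)$ symmetry, zero temperature and grounded
boundaries, and we have not tried to estimate $\kappa_0$. The comparison inequality is abelian,
so the proof does not cover $O(n)$ rotors with $n\ge3$. Nor does it cover compact versions of
the higher-derivative theories of \cite{Evnin}, or networks with unbounded degrees. It would be
interesting to know whether the harmonic criterion remains exact in these settings.

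\end{document}
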